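\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newtheorem{teo}{Theorem}[section]
\newtheorem{prop}[teo]{Proposition}
\newtheorem{lem}[teo]{Lemma}
\newtheorem{conj}[teo]{Conjecture}
\newtheorem{defini}[teo]{Definition}

\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\Qbar}{\overline{\mathbb Q}}
\newcommand{\AAA}{\mathbb A}
\newcommand{\cA}{\mathcal A}
\newcommand{\cO}{\mathcal O}
\newcommand{\cH}{\mathcal H}
\newcommand{\cU}{\mathcal U}
\newcommand{\Sp}{\mathbf{Sp}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\tr}{tr}

\title{Galois orbits of split abelian surfaces in complete families}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11G18, 14G35, 11G10, 11G50}
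\keywords{Zilber--Pink conjecture, Humbert surfaces, Galois orbits, discriminants}

\begin{document}

\begin{abstract}
Assume the generalised Riemann hypothesis. We prove a large Galois orbits bound for the split points of a complete Hodge generic curve in $\cA_2$. We deduce the Zilber--Pink prediction for the split points of complete Hodge generic subvarieties of $\cA_2^r$ defined over $\Qbar$.
\end{abstract}

\maketitle

\section{Introduction}

This article concerns a case of the following conjecture.

\begin{conj}[Zilber--Pink; see \cite{Pink}, Conjecture 1.3]\label{ZP}
Let $V$ be an irreducible Hodge generic subvariety of a connected Shimura variety. Then the points of $V$ lying on special subvarieties of codimension greater than $\dim V$ are not Zariski dense in $V$.
\end{conj}

Here, Hodge generic means contained in no proper special subvariety.

Let $\cA_2$ be the moduli space of principally polarized abelian surfaces. We call an abelian surface \emph{split} if it is geometrically isogenous to a product of two non-isogenous elliptic curves. The surface $A_P$ at a split point $P\in\cA_2$ contains exactly two elliptic subgroups, and they have the same degree $n(P)$. The point $P$ then lies on a special divisor, namely the Humbert surface of discriminant $n(P)^2$. We call a point of $\cA_2^r$ split if all of its coordinates are. Conjecture \ref{ZP} predicts a positive answer to the following question.

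\vspace{0.2cm}
\textbf{The simultaneous splitting problem.}
\textit{Let $V\subset\cA_2^r$ be irreducible, Hodge generic, and of dimension less than $r$. Do its split points lie in a proper closed subset of $V$?}
\vspace{0.2cm}

For $r=2$, this asks whether two unrelated one-parameter families of abelian surfaces split together at only finitely many parameters.

The Pila--Zannier method \cite{PZ} reduces such questions to lower bounds for Galois orbits (see \cite{DR}, \cite{HP16}). Habegger and Pila \cite{HP12} obtained these bounds for asymmetric curves in $Y(1)^n$. Daw and Orr \cite{DO} obtained them for curves with multiplicative degeneration, using the $G$-function method of Bombieri \cite{Bom} and Andr\'e \cite{And89}. Recently, Conjecture \ref{ZP} was proved without any degeneration hypothesis for curves in $\cA_2$ over $\Qbar$ by OpenAI \cite{OAI1}, \cite{OAI2}, and for curves in $Y(1)^3$ by Papas \cite{Papas}. The height bounds of \cite{OAI1} and \cite{Papas} require two special conditions imposed on a common factor, whereas in the problem above each factor satisfies only one. For a single condition on a complete curve, a theorem of Cadoret and Tamagawa \cite{CT} shows that the degrees of the split points tend to infinity, but it gives no rate.

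We answer the question for complete subvarieties under the generalised Riemann hypothesis for Dedekind zeta functions (GRH). To our knowledge, it was open even for complete curves and under this hypothesis.

\begin{teo}\label{maintheorem}
Assume GRH. Let $V\subset\cA_2^r$ be a complete, irreducible, Hodge generic subvariety over $\Qbar$ with $\dim V<r$. Then the split points of $V$ are not Zariski dense in $V$.
\end{teo}

For curves, only one of the families needs to be complete, and the other can have any dimension.

\begin{teo}\label{twofamilies}
Assume GRH. Let $A$ and $B$ be principally polarized abelian schemes over a smooth irreducible curve $U$ over $\Qbar$, with no non-zero homomorphism between their geometric generic fibres. Suppose that $A$ has relative dimension $2$, and that the closure of the image of $U$ in $\cA_2$ is a complete Hodge generic curve. Then there are only finitely many $P\in U(\Qbar)$ such that $A_P$ is split and $\End(B_P)\otimes\QQ$ is larger than the endomorphism algebra of the geometric generic fibre of $B$.
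\end{teo}

By \cite{OAI2}, a Hodge generic curve in $\cA_2$ over $\Qbar$ has only finitely many points isogenous to the square of an elliptic curve. Hence, ``split'' can be replaced by ``non-simple'' in both theorems. They both rest on the following bound, in which $h_F$ denotes the stable Faltings height.

\begin{teo}\label{LGO}
Assume GRH. Let $Z\subset\cA_2$ be a complete, irreducible, Hodge generic curve over $\Qbar$. There exist constants $c$ and $\kappa$ such that every split point $P\in Z(\Qbar)$ satisfies
\[
\max\{n(P),h_F(A_P)\}\leq c\,[\QQ(P):\QQ]^{\kappa}.
\]
\end{teo}

The points in Theorem \ref{LGO} are analytically dense in $Z$ (see \cite{BBDU}, Theorem 1.3). Complete curves are abundant, since the boundary of the Satake compactification of $\cA_2$ has codimension two.

To prove Theorem \ref{LGO}, we compare $n=n(P)$ with the discriminant $\Delta_K$ of a field of definition $K$, of degree $d$. Completeness gives $h_F(A_P)\ll n$. The two elliptic curves have isomorphic $n$-torsion, so a small prime at which their traces of Frobenius differ gives, roughly, $n\ll(\log|\Delta_K|)^{1+\eta}$. The elementary bound for a discriminant in terms of a height gives $\log|\Delta_K|\ll d^2n$, which just fails to bound $n$. We replace it by $\log|\Delta_K|\ll d^5n^{1-\delta}$. The saving comes from the ramified primes: at such a prime, $P$ is close to one of its conjugates, and parallel transport matches their endomorphisms.

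We exploit this relation by successively cutting out subvarieties through the point with auxiliary polynomials. This descent is modelled on the interpolation theorem of \cite{OAI1}, where a point and a Frobenius conjugate both lie close to a fixed centre. In our situation the centre moves with $P$. The small prime is obtained as in Faltings \cite{Fal} and Serre \cite{Serre}. The use of GRH to find small primes in problems on special subvarieties goes back to Edixhoven \cite{Edi}.

We emphasise that our three theorems are conditional. GRH is used once, in Section \ref{prime}. A proof of it is claimed in the preprint \cite{ERH}, which we have not checked and do not use. We do not treat Humbert surfaces of non-square discriminant, nor the simultaneous splitting problem for arbitrary non-complete $V$.

\section{Preliminaries}

We begin by fixing notation.

\subsection{Heights}\label{heights}
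For a place $v$ of a number field $K$, the absolute value $|\cdot|_v$ extends the usual real or $p$-adic one, and $d_v:=[K_v:\QQ_v]/[K:\QQ]$. For a tuple $z$ over $K$, we write $\|z\|_v$ for the maximum norm and put
\[
h(z):=\sum_v d_v\log\max\{1,\|z\|_v\}.
\]
The height of a finite collection of polynomials is that of the tuple of all their coefficients.

Consider a homogeneous linear system over $K$ in $m$ unknowns, whose coefficients have joint height $H$. By Cramer's rule, its solution space is spanned by vectors of height at most $m(H+\log m)$.

\subsection{Discriminants}
If $K'/K$ has degree $m$ and is unramified outside a finite set $\Sigma$ of rational primes, then, by \cite{Serre}, Proposition 4,
\begin{align}\label{hensel}
\log|\Delta_{K'}|\leq m\log|\Delta_K|+[K':\QQ]\sum_{p\in\Sigma}(\log p+\log m).
\end{align}

\subsection{Split surfaces}\label{split}
Let $E$ and $E'$ be the elliptic subgroups of a split principally polarized surface $A$, and let $n$ be their degree. We recall the following from \cite{BL}, Chapter 12. We have $E\cap E'=E[n]=E'[n]$. The dual $\pi:A\to E$ of the inclusion $i:E\to A$ satisfies $\pi i=n$. The endomorphism
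\[
\epsilon:=2i\pi-n
\]
acts as $n$ on $E$ and as $-n$ on $E'$. On $H^1(A)$, it has trace $0$ and determinant $n^4$, and $\epsilon/n$ is an isometry for the Hodge metric.

\subsection{Monodromy}
For an abelian scheme over a smooth complex variety, the connected algebraic monodromy group is normal in the derived generic Mumford--Tate group (\cite{And92}, Theorem 1). In particular, a Hodge generic curve in $\cA_2$ has Zariski dense monodromy in $\Sp_4$. We will need the following standard consequence.

\begin{lem}\label{monodromy}
Let $A$ and $B$ be abelian schemes over a smooth irreducible complex variety. Suppose that $A$ has relative dimension $2$ and Zariski dense monodromy in $\Sp_4$, and that $\Hom(A_w,B_w)=0$ for very general $w$. Then the algebraic monodromy group of $A\times B$ contains $\Sp_4\times\{1\}$.
\end{lem}

\begin{proof}
The monodromy Lie algebra has an ideal $\mathfrak s$, defined over $\QQ$, that maps isomorphically to $\mathfrak{sp}_4$. The generic Mumford--Tate Lie algebra is a direct sum of ideals $\mathfrak s\oplus\mathfrak r$. Write $\mu=\mu_{\mathfrak s}+\mu_{\mathfrak r}$ for the Hodge grading, which has eigenvalues $0$ and $1$ on homology. On $H_1(A_w)$, the element $\mu_{\mathfrak s}$ has eigenvalues $\pm\frac12$ and $\mu_{\mathfrak r}=\frac12$.

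Suppose that $H_1(B_w,\CC)$ contains a non-trivial representation of $\mathfrak s$, of highest weight $(m_1,m_2)$. The extreme eigenvalues of $\mu_{\mathfrak s}$ on it are $\pm(m_1+m_2)/2$. Hence, it is the standard representation, and $\mu_{\mathfrak r}=\frac12$ on its isotypic component. Then $\Hom_{\mathfrak s}(H_1(A_w,\QQ),H_1(B_w,\QQ))$ is non-zero and is killed by $\mu$, contrary to our hypothesis.
\end{proof}

\subsection{Complete families}\label{families}
Let $\cA_{2,3}$ be the fine moduli space with symplectic level $3$ structure.

\begin{defini}
A complete family is a smooth, projective, geometrically irreducible curve $C$ over a number field $k\subset\CC$ containing the cube roots of unity, together with a morphism $C\to\cA_{2,3}$ that is birational onto a Hodge generic curve.
\end{defini}

Except in Section \ref{local}, we fix a complete family until the end of Section \ref{prime}, and implied constants may depend on it. We denote by $A\to C$ the resulting abelian scheme and by $\cH$ the bundle $H^1_{\rm dR}(A/C)$ with its Gauss--Manin connection. For a split point $P\in C(\Qbar)$, we write
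\[
K:=k(P),\qquad d:=[K:k],\qquad n:=n(P).
\]
Since the $3$-torsion of $A_P$ is rational over $K$, all of its endomorphisms are defined over $K$ (\cite{Silverberg}, Theorem 2.4). In particular, so are $E$, $E'$, and $\epsilon$.

\section{Comparing heights with the degree}\label{comparing}

The geometric generic fibre of $A$ is the Jacobian of a smooth curve. The moduli stack of stable curves has a finite cover by a projective $\ZZ$-scheme (\cite{dJ}, 2.24). Hence, there exist a finite cover $C'\to C$, a normal projective flat model $\mathcal C'$ of $C'$ over a ring of integers, and a stable curve $\mathcal X\to\mathcal C'$ of genus $2$ whose Jacobian over $C'$ is the pullback of $A$.

The fibres over $C'$ are of compact type, so the Cartier divisor of non-separating nodes on $\mathcal C'$ is vertical. It is therefore bounded by the divisor of a positive integer $M_0$.

The Faltings height is the height attached to the Hodge line bundle of $\mathcal X$. This bundle is ample on $C'$, and its metric is continuous because $A$ does not degenerate. Hence, $P\mapsto h_F(A_P)$ is an ample Weil height on $C$.

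\begin{prop}\label{heightbound}
For split points $P\in C(\Qbar)$, we have $\max\{1,h_F(A_P)\}\ll n$.
\end{prop}

\begin{proof}
We lift $P$ to $C'$ and work over a sufficiently large number field. We first bound $h(j(E))$.

Let $v$ be archimedean. By compactness, the Riemann form of $A_P$ is bounded below on non-zero periods by a positive constant independent of $P$ and $v$. Its restriction to $E$ is $n$ times the principal form. The minimum of the latter is $1/\operatorname{Im}\tau$, where $\tau$ is the reduced period of $E$. Hence, $\operatorname{Im}\tau\ll n$ and $\log\max\{1,|j(E)|_v\}\ll n$.

Let $v$ be finite, and suppose that $q:=-\ord_vj(E)$ is positive. We use the monodromy pairing of \cite{SGA7}, Sections 10 and 12. The character group of the toric part of the reduction of $A_P$ is the first homology of the dual graph of the stable fibre. It is generated by simple cycles $x$. The number $\langle x,x\rangle$ is the sum of the thicknesses of the nodes on $x$, and so it is at most $\ord_vM_0$.

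The character group for $E$ is $\ZZ$, with $\langle1,1\rangle=q$. Since $i$ and $\pi$ are dual, $u:=\pi^*(1)$ satisfies $\langle u,x\rangle=q\,i^*(x)$ for all $x$. In particular, $\langle u,u\rangle=nq$. Some simple cycle $x$ has $i^*(x)\neq0$, and the Cauchy--Schwarz inequality gives
\[
q^2\leq\langle u,x\rangle^2\leq nq\ord_vM_0.
\]
Thus, $q\leq n\ord_vM_0$.

Summing over $v$, we obtain $h(j(E))\ll n$, and likewise for $E'$. We have $h_F(E)\leq h(j(E))/12+O(1)$ by \cite{Sil}, Proposition 2.1. The isogeny $E\times E'\to A_P$ has degree $n^2$, so it increases the Faltings height by at most $\log n$ (\cite{Fal}, Lemma 5). The result follows.
\end{proof}

\begin{lem}\label{matrixheight}
Fix a basis of $\cH$ on a dense open subset of $C$. For split points $P$ of this subset, the matrix $\phi$ of $\epsilon$ on $\cH_P$ satisfies $h(\phi)\ll n$.
\end{lem}

\begin{proof}
We may ignore finitely many $P$. The first relative hypercohomology of $\cO_{\mathcal X}\to\omega_{\mathcal X/\mathcal C'}$ is a vector bundle on $\mathcal C'$. Its formation commutes with base change, and it agrees with $\cH$ on a dense open subset of $C'$. It defines norms on $\cH_P$ at the finite places. At the archimedean places, we use the Hodge metric.

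Write $A_P=\operatorname{Jac}(X)$. Then $\pi$ restricts to a finite morphism $X\to E$, and $\epsilon$ acts on $H^1_{\rm dR}(X)$ as $2\pi^*\pi_*-n$. By the main result of \cite{Cais}, the lattices defined in the above manner by semistable models are preserved by pullback and trace along finite morphisms of the generic fibres. Hence, $\epsilon$ has operator norm at most $1$ at the finite places. It has norm $n$ at the others.

For any fixed rational section $e$ of this metrized bundle or of its dual, the theory of local heights gives
\[
\sum_vd_v\log\max\{1,\|e(P)\|_v\}\ll\max\{1,h_F(A_P)\}.
\]
We apply this to the basis and the dual basis, and use Proposition \ref{heightbound}.
\end{proof}

\section{Height bounds from local relations}\label{local}

This section does not involve abelian varieties. Let $k\subset\CC$ be a number field, let $M$ be a positive integer, and let $a$ and $y=(y_1,\ldots,y_N)$ be variables. Consider finitely many series
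\[
f_l=\sum_{j\geq0}f_{l,j}(y)\frac{a^j}{j!},\qquad f_{l,j}\in\cO_k[1/M][y].
\]
We assume that the following hold for some constant $c_0\geq1$.
\begin{itemize}
\item[(H1)] We have $\deg f_{l,j}\leq c_0(j+1)$ and $h(f_{l,j})\leq c_0(j+1)^2$.
\item[(H2)] Let $\Gamma\subset\AAA^{N+1}_\CC$ be an irreducible curve on which $a$ is not identically zero, and let $t$ be a point of its normalization with $a(t)=0$. Then
\[
\min_l\ord_tf_l\leq c_0(\deg\Gamma)^2.
\]
\end{itemize}

Let $z=(a,y)$ be a point with $a\neq0$ and with coordinates in a finite extension of $k$. Let $v$ be a place of that extension above a prime $p\nmid M$. If $|a|_v\leq p^{-2/(p-1)}$, then
\begin{align}\label{factorial}
|a^j/j!|_v\leq|a|_v^{j/2}.
\end{align}
We say that $v$ is \emph{admissible} for $z$ if $|a|_v\leq p^{-2/(p-1)}$, if $\|y\|_v\leq1$, and if all of the $v$-adically convergent sums $f_l(z)$ vanish. We put
\[
w(z):=\sum_{v\text{ admissible}}d_v\log|a|_v^{-1}.
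\]
Clearly, $w(z)\leq h(z)$.

\begin{teo}\label{saving}
There exists $\delta\in(0,1)$, independent of $z$ and of its field of definition, such that
\[
w(z)\leq9\max\{1,h(z)\}^{1-\delta}.
\]
\end{teo}

The proof occupies the rest of this section. We may assume that $w:=w(z)$ is positive, and we put
\[
H:=\max\{1,h(z)\},\qquad R:=\lceil8H/w\rceil\geq8.
\]
We call a quantity \emph{moderate} if it is at most $R^c$, where $c$ is independent of $z$. It suffices to show that $H$ is moderate, since then $H\leq(9H/w)^c$.

We will make at most $N$ substitutions in ${\rm GL}_N(\ZZ)$, with moderate entries, in the variables $y$. These preserve degrees, (H2), and the admissible places. They change $h(z)$, and the heights of polynomials of moderate degree, by moderate amounts.

\subsection{Dividing power series}
Given a positive integer $\omega$, we assign the weight $|\alpha|-\omega j$ to the monomial $a^jy^\alpha$. The weight of an element of $k[y][[a]]$ is the supremum of the weights of its monomials. We say that $G\in k[y][[a]]$ is \emph{regular in $y_i$ of degree $b$} if $G(0,y)$ has total degree $b$ and contains the monomial $y_i^b$.

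\begin{lem}\label{division}
Let $G$ be regular in $y_i$ of degree $b$, and suppose that $G$ has weight $b$. Every $\Phi\in k[y][[a]]$ can be written uniquely as $QG+\Psi$ with $\deg_{y_i}\Psi<b$. The weights of $Q$ and $\Psi$ are at most the weight of $\Phi$.
\end{lem}

\begin{proof}
We determine the coefficients of $a^0,a^1,\ldots$ in turn, by Euclidean division by $G(0,y)$ with respect to $y_i$. For a dividend of total degree $D$, this division has remainder of total degree at most $D$ and quotient of total degree at most $D-b$. The bounds follow by induction.
\end{proof}

\subsection{The inductive step}
By a \emph{chain of length $i$}, where $0\leq i\leq N$, we mean polynomials
\[
F_j\in k[a,y_j,\ldots,y_N]\qquad(1\leq j\leq i)
\]
of moderate degree and height, such that $F_j(z)=0$ and $F_j$ is regular in $y_j$. We write $f_l^{<T}$ for the sum of the terms of $f_l$ of degree less than $T$ in $a$.

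\begin{prop}\label{step}
Suppose that we are given a chain of length $i$. Then there exist moderate integers $m\geq0$ and $L>2m$ such that, with $T:=RL$, there is an identity
\begin{align}\label{identity}
a^mF=\sum_lU_lf_l^{<T+m}+\sum_{j=1}^iV_jF_j+a^{T+m}S
\end{align}
between polynomials over $k$ of moderate degree and height, in which $F$ is a non-zero element of $k[a,y_{i+1},\ldots,y_N]$ of degree at most $L$. If $i=N$, we can take $F$ to be constant.
\end{prop}

\begin{proof}
It suffices to control the degrees. Indeed, once moderate bounds for them are fixed, \eqref{identity} is a homogeneous linear system in the coefficients of $F$, $S$, the $U_l$, and the $V_j$. It has moderate size and, by (H1), moderate height. By Section \ref{heights}, if it has a solution with $F\neq0$, then it has one of moderate height.

\emph{Eliminating $y_1,\ldots,y_i$.} Choose a moderate $\omega$ exceeding $c_0$ and the degrees of the $F_j$. Then each $f_l$ has weight at most $c_0$, and $F_j$ has weight $b_j:=\deg F_j(0,y)$. Applying Lemma \ref{division} to $F_1,\ldots,F_i$ in turn, we see that
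\[
\mathcal B:=k[y][[a]]/(F_1,\ldots,F_i)
\]
is free over $k[y_{i+1},\ldots,y_N][[a]]$, with basis the monomials $y_1^{\alpha_1}\cdots y_i^{\alpha_i}$ for which $\alpha_j<b_j$. Its rank is moderate. The quotients and coordinates obtained in reducing a series to this basis have weight at most that of the series.

Let $f$ be a $k$-linear combination of the $f_l$, and let $g$ be the determinant of multiplication by $f$ on $\mathcal B$ (so $g=1$ if $\mathcal B=0$). Then $g$ has moderate weight. Using the adjugate matrix and dividing once more, we obtain
\begin{align}\label{norm}
g=Qf+\sum_{j=1}^iQ_jF_j,
\end{align}
where $Q$ and the $Q_j$ have moderate weight.

\emph{Bounding the order of $g$.} Put $y_{i+1}=\cdots=y_N=0$. Then $\mathcal B$ becomes a finite free $k[[a]]$-algebra. Hence, $g(a,0)$ is the product of the values of $f$ at a moderate number of solutions of $F_1=\cdots=F_i=0$ in Puiseux series without poles, counted with multiplicity.

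The algebraic set
\[
F_1=\cdots=F_i=y_{i+1}=\cdots=y_N=0
\]
meets the hyperplane $a=0$ in finitely many points. Therefore, each of these solutions is a branch of a one-dimensional irreducible component of this set. By B\'ezout's theorem, such a component has moderate degree. By (H2), a general choice of $f$ has moderate order on all of the branches. We conclude that
\[
g=a^mg',\qquad g'(0,y)\neq0,
\]
where $m$ is moderate and $g'$ has moderate weight.

\emph{Constructing $F$.} If $i=N$, then $g'$ is a unit in $k[[a]]$. In that case, we take $L=2m+1$, $F=1$, and $Q'=1/g'$.

Suppose that $\nu:=N-i$ is positive. After a temporary linear change of $y_{i+1},\ldots,y_N$, the series $g'$ is regular in $y_{i+1}$, of moderate degree $b$. We increase $\omega$ by the weight of $g'$, after which $g'$ has weight $b$. For $F\in k[a,y_{i+1},\ldots,y_N]$ of degree at most $L$, Lemma \ref{division} gives $F=Q'g'+\Psi$, where $Q'$ and $\Psi$ have weight at most $L$. The congruence $\Psi\equiv0\bmod a^T$ imposes at most
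\[
Tb(L+\omega T)^{\nu-1}=Rb(1+\omega R)^{\nu-1}L^\nu
\]
linear conditions on $F$. On the other hand, $F$ has more than $L^{\nu+1}/(\nu+1)!$ coefficients. Hence, there is a non-zero solution for some moderate $L>2m$.

In both cases, $a^mF\equiv Q'g\bmod a^{T+m}$. We substitute \eqref{norm} and truncate every series modulo $a^{T+m}$. The truncation of a series of moderate weight has moderate degree, so we obtain \eqref{identity}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{saving}]
We start from the empty chain. Given a chain of length $i$, apply Proposition \ref{step}. Let $\mathbf c$ be the tuple of coefficients of $F$, $S$, the $U_l$, and the $V_j$.

At an admissible place, $f_l(z)=0$ and \eqref{factorial} give $|f_l^{<T+m}(z)|_v\leq|a|_v^{(T+m)/2}$. Since $F_j(z)=0$ and $T\geq2m$, it follows from \eqref{identity} that
\[
|F(z)|_v\leq\|\mathbf c\|_v\,|a|_v^{(T-m)/2}\leq\|\mathbf c\|_v\,|a|_v^{T/4}.
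\]
At the other places, we use the trivial bound for a polynomial of degree $L$. If $F(z)\neq0$, the product formula yields
\[
2LH\leq\frac{Tw}{4}\leq Lh(z)+h(\mathbf c)+(N+1)\log(L+1).
\]
The right-hand side exceeds $LH$ by at most a moderate amount. Hence, $H$ is moderate, as required.

If $F(z)=0$, then $i<N$. Since $a\neq0$ at $z$, we may divide $F$ by a power of $a$ and assume that $F(0,y)\neq0$. A substitution $y_j\mapsto y_j+c_jy_{i+1}$ for $j>i+1$, with suitable integers $0\leq c_j\leq L$, makes $F$ regular in $y_{i+1}$. It preserves the conditions on $F_1,\ldots,F_i$. We thus obtain a chain of length $i+1$. This can happen at most $N$ times, so the exponents implicit in the word moderate remain independent of $z$.
\end{proof}

\section{The multiplicity estimate}\label{multiplicity}

We return to our complete family and define the series to which Theorem \ref{saving} will be applied.

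\subsection{Choosing charts}\label{charts}
We fix a positive multiple $M$ of $6\Delta_k$ such that the following hold.
\begin{itemize}
\item[(1)] The curve $C$ extends to a smooth projective curve over $\cO_k[1/M]$, and $A$ extends to an abelian scheme over it.
\item[(2)] This model is covered by finitely many affine open subsets $\cU$. Each is equipped with a basis of $\cH$ and with a closed immersion $s=(s_1,\ldots,s_m)$ into affine space such that $s_1:\cU\to\AAA^1$ is \'etale.
\end{itemize}

Fix such a chart. With $\partial=d/ds_1$, the horizontal sections of $\cH$ are the solutions of a system $\partial u=\Lambda u$. We lift the derivation $\partial$ and the matrix $\Lambda$ to $\cO_k[1/M][s]$, and we put
\[
\Lambda_0:=1,\qquad\Lambda_{j+1}:=\partial\Lambda_j+\Lambda_j\Lambda,\qquad Y(s,a):=\sum_{j\geq0}\Lambda_j(s)\frac{a^j}{j!}.
\]
Then $Y(s,a)$ is the matrix of parallel transport from a point $s$ of $\cU$ to the nearby point with first coordinate $s_1+a$.

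We take as variables $y=(s,\xi,\phi,\phi',\theta)$, where $\xi$ is an $m$-tuple, $\phi$ and $\phi'$ are $4\times4$ matrices, and $\theta$ is a scalar. We write $s':=s+a\xi$. The series $f_l$ are
\begin{itemize}
\item[(a)] generators of the ideal of $\cU$, evaluated at $s$ and at $s'$;
\item[(b)] the polynomials $\xi_1-1$, $\tr\phi$, and $\theta\det\phi-1$;
\item[(c)] the entries of $\phi'Y(s,a)-Y(s,a)\phi$.
\end{itemize}
By induction, $\deg\Lambda_j\ll j$ and $h(\Lambda_j)\ll j\log(j+2)$. Hence, (H1) holds.

\subsection{Orders of vanishing along curves}

\begin{prop}\label{H2}
These series satisfy {\rm(H2)}.
\end{prop}

\begin{proof}
Let $\Gamma$ and $t$ be as in (H2), and put $D:=\deg\Gamma$. Let $\overline\Gamma$ be the smooth projective model of $\Gamma$. Its genus $g$ is at most $D^2$.

If one of the polynomials in (a) or (b) is non-zero on $\Gamma$, then its order at $t$ is $O(D)$. We may therefore assume that they all vanish on $\Gamma$. Then $s$ and $s'$ define morphisms $\overline\Gamma\to C_\CC$ of degree at most $D$. They agree at $t$, and they are distinct because $s_1'-s_1=a$. In particular, at least one of them is non-constant. By (b), the matrix $\phi(t)$ is not scalar. Near $t$, the series $Y$ is the horizontal section of
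\[
\mathcal E:=\mathcal Hom(s^*\cH,s'^*\cH)
\]
whose value at $t$ is the identity.

We claim that $\phi'Y-Y\phi$ is not identically zero. Suppose otherwise. Let $\rho$ and $\rho'$ be the monodromy representations of $\pi_1(\overline\Gamma,t)$ on $H^1(A_{s(t)},\ZZ)$ induced by $s$ and $s'$. The entries of $\phi$ and $\phi'$ are rational functions on $\overline\Gamma$. Hence, continuing the identity $\phi'Y=Y\phi$ along a loop $\gamma$, we find that $\phi(t)=\phi'(t)$ commutes with
\[
c(\gamma):=\rho'(\gamma)\rho(\gamma)^{-1}.
\]
We have $\rho(\gamma)c(\gamma')\rho(\gamma)^{-1}=c(\gamma)^{-1}c(\gamma\gamma')$. The group generated by the $c(\gamma)$ is therefore normalized by the image of $\rho$, and hence also by that of $\rho'$. One of these images is Zariski dense in $\Sp_4$. Thus, the Zariski closure of the group is normal in $\Sp_4$. It centralizes a non-scalar matrix, so it is contained in $\{\pm1\}$. Since $c(\gamma)\equiv1\bmod3$, we conclude that $\rho=\rho'$.

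It follows that $Y$ is a global isomorphism of integral local systems. By the theorem of the fixed part, it comes from an isomorphism between $s^*A$ and $s'^*A$ that is the identity at $t$. This isomorphism respects the polarizations and the level structures. Hence, $s$ and $s'$ induce the same non-constant map to $\cA_{2,3}$. Since $C$ is birational onto its image, we obtain $s=s'$, a contradiction. This proves the claim.

Choose a non-zero entry $\psi$ of $\phi'Y-Y\phi$. We can write $\psi=\langle u,Y\rangle$, where $u$ is a rational section of $\mathcal E^\vee$ that is regular at $t$ and has $O(D)$ poles, counted with multiplicity. Let $\mathcal F\subseteq\mathcal E^\vee$ be the smallest subbundle that is stable under the connection and generically contains $u$, and let $b\leq16$ be its rank. As $C$ is complete, the connection has no poles. Hence, $\deg\mathcal F=0$.

The Wronskian $W:=u\wedge\nabla u\wedge\cdots\wedge\nabla^{b-1}u$ is a non-zero rational section of
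\[
\det\mathcal F\otimes(\Omega^1_{\overline\Gamma})^{\otimes b(b-1)/2},
\]
and it has $O(D)$ poles. Therefore, $\ord_tW\ll D+g\ll D^2$. Near $t$, the restriction of $Y$ to $\mathcal F$ belongs to a horizontal basis of $\mathcal F^\vee$. In that basis, $W$ is a determinant of holomorphic functions, one of whose rows is $(\psi,\psi',\ldots,\psi^{(b-1)})$. Thus,
\[
\ord_t\psi\leq\ord_tW+b-1\ll D^2.\qedhere
\]
\end{proof}

\section{Upper bounds for discriminants}

\begin{prop}\label{discriminant}
There exists $\delta\in(0,1)$ such that, for split points $P\in C(\Qbar)$,
\[
\log|\Delta_K|\ll d^5n^{1-\delta}.
\]
\end{prop}

\begin{proof}
Let $P'\neq P$ be a conjugate of $P$ over $k$, and let $\cU$ be a chart whose generic fibre contains $P$. Let $\phi$ be the matrix of $\epsilon$, and let $\phi'$ be the matrix of the conjugate endomorphism $\epsilon'$ of $A_{P'}$. Provided that $a:=s_1(P')-s_1(P)$ is non-zero, we put
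\[
z(P',\cU):=\left(a,\ s(P),\ \frac{s(P')-s(P)}{a},\ \phi,\ \phi',\ n^{-4}\right).
\]
This point is defined over $K':=k(P,P')$, and $[K':\QQ]\ll d^2$. By Proposition \ref{heightbound} and Lemma \ref{matrixheight}, its height is $O(n)$. By Theorem \ref{saving} and Proposition \ref{H2},
\begin{align}\label{wbound}
w(z(P',\cU))\ll n^{1-\delta}.
\end{align}

Let $p$ be a prime that ramifies in $K$, with $p>2d$ and $p\nmid Mn$. We claim that some place above $p$ is admissible for one of the points $z(P',\cU)$.

Embed $\Qbar$ in $\overline\QQ_p$ so that the induced prime $\mathfrak p$ of $K$ is ramified. Since $p$ is unramified in $k$, the ramification index $e$ of $\mathfrak p$ is at most $d$. Moreover, the inertia group of $\QQ_p$ fixes $k$, and contains an element $\tau$ such that $P':=\tau P$ differs from $P$. Let $v$ be the induced place of $K'$, let $\cO_v$ be its completed valuation ring, and put $I:=\mathfrak p\cO_v$. The elements of $I$ have absolute value at most
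\[
p^{-1/e}\leq p^{-2/(p-1)},
\]
so $I$ has topologically nilpotent divided powers.

Every integer of $K_{\mathfrak p}$ is congruent modulo $\mathfrak p$ to an element of the maximal unramified subfield, and $\tau$ fixes that subfield. Hence, the inclusion $\cO_K\to\cO_v$ is congruent to $\tau$ modulo $I$. It follows that $P$ and $P'$ agree modulo $I$. For the same reason, $\epsilon$ and $\epsilon'$ induce the same endomorphism of the common abelian scheme over $\cO_v/I$.

Choose $\cU$ containing the reduction of $P$. As $s_1$ is \'etale, it is a coordinate on the residue disc of $P$. Therefore, $a\in I$ is non-zero and divides $s(P')-s(P)$ in $\cO_v$. All of the coordinates of $z(P',\cU)$ are thus integral at $v$.

The de Rham cohomology groups of $A_P$ and $A_{P'}$ over $\cO_v$ are functorially identified with the crystalline cohomology of their common reduction modulo $I$. The resulting isomorphism between them is given by the Taylor series of the Gauss--Manin connection (see \cite{BO}, Sections 6 and 7, and \cite{Ber}, V.3.6). That is, it has matrix $Y(s(P),a)$. By functoriality,
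\[
\phi'\,Y(s(P),a)=Y(s(P),a)\,\phi
\]
over $K'_v$. The polynomials in (a) and (b) of Section \ref{charts} vanish by construction and by Section \ref{split}. This proves the claim.

An admissible place above $p$ contributes at least $(\log p)/[K':\QQ]$ to $w(z(P',\cU))$. There are $O(d)$ pairs $(P',\cU)$. By \eqref{wbound}, the primes considered above therefore satisfy $\sum\log p\ll d^3n^{1-\delta}$. The primes with $p\leq2d$ or $p\mid Mn$ satisfy $\sum\log p\ll d+\log n$. The result now follows from \eqref{hensel}, applied to $K/\QQ$.
\end{proof}

\section{Choosing a prime}\label{prime}

Let $K'/K$ be a Galois extension of number fields with group $G$, and let $\mathcal K\subset G$ be a conjugacy class. Let $\pi_{\mathcal K}(x)$ count the unramified primes of $K$ of norm at most $x$ with Frobenius class $\mathcal K$. Under GRH, the theorem of Lagarias and Odlyzko (see \cite{Serre}, Th\'eor\`eme 4) states that
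\begin{align}\label{cheb}
\left|\pi_{\mathcal K}(x)-\frac{|\mathcal K|}{|G|}\operatorname{Li}(x)\right|\ll\frac{|\mathcal K|}{|G|}\,x^{1/2}\left(\log|\Delta_{K'}|+[K':\QQ]\log x\right),
\end{align}
with an absolute implied constant.

\begin{prop}\label{smallprime}
Assume GRH, and let $\eta>0$. For split points $P\in C(\Qbar)$,
\[
n\ll_\eta\left(\log|\Delta_K|+d\log3n\right)^{1+\eta}.
\]
\end{prop}

\begin{proof}
The curves $E$ and $E'$ have good reduction outside $M$, and $M$ is even. Let $\mathcal R$ be the $\ZZ_2$-span of the image of the absolute Galois group of $K$ in $\End(T_2E)\times\End(T_2E')$. It is an algebra of rank at most $8$. Since $E$ and $E'$ are not isogenous, Faltings' theorem \cite{Fal} shows that the difference of the two traces is a non-zero linear form on $\mathcal R$. Dividing it by a power of $2$, we obtain a surjective linear form $\lambda:\mathcal R\to\ZZ_2$.

Let $G$ be the image of the Galois group in $(\mathcal R/2\mathcal R)^\times$, and let $K'/K$ be the corresponding extension. Then $|G|\leq2^8$, and $K'/K$ is unramified outside $M$. As $G$ spans $\mathcal R/2\mathcal R$, there is a conjugacy class $\mathcal K$ on which $\lambda$ is odd.

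Put $Q:=\log|\Delta_K|+d\log3n$. By \eqref{hensel}, $\log|\Delta_{K'}|\ll Q$. Let $x=cQ^{2+2\eta}$, where $c$ is large in terms of $\eta$ and the family. Then \eqref{cheb} gives $\pi_{\mathcal K}(x)\gg x/\log x$. Only $O(Q)$ primes of $K$ divide $Mn$. Hence, there is a prime $v\nmid Mn$ of norm at most $x$ at which the traces of Frobenius $a_v(E)$ and $a_v(E')$ are distinct.

These traces are congruent modulo $n$, because $E[n]=E'[n]$. By Hasse's bound, $n\leq4x^{1/2}$.
\end{proof}

\section{Lower bounds for Galois orbits}

\begin{proof}[Proof of Theorem \ref{LGO}]
Let $C$ be the normalization of an irreducible component of the preimage of $Z$ in $\cA_{2,3}$. Over a suitable number field, it is a complete family. The map $C\to Z$ is finite and surjective, so a point $P$ of $Z$ has a lift of degree $d\ll[\QQ(P):\QQ]$.

We combine Proposition \ref{discriminant} with Proposition \ref{smallprime}, taking $\eta=\delta$. This gives
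\[
n\ll(d^5n^{1-\delta})^{1+\delta}\leq d^{10}n^{1-\delta^2}.
\]
Hence, $n\ll d^{10/\delta^2}$. The bound for the height follows from Proposition \ref{heightbound}.
\end{proof}

\section{Proofs of Theorems \ref{maintheorem} and \ref{twofamilies}}

We now carry out the Pila--Zannier method. Definable will mean definable in $\RR_{\rm an,exp}$. We use the following three results.

\begin{teo}[\cite{HP16}, Corollary 7.2]\label{counting}
Let $\mathcal Z\subseteq\RR^a\times\RR^b$ be definable, and let $\eta>0$. There exists $c$ with the following property. Suppose that $T\geq1$, and that the points of $\mathcal Z$ whose first component lies in $(\ZZ\cap[-T,T])^a$ have more than $cT^\eta$ distinct second components. Then $\mathcal Z$ contains a continuous definable path whose first component is semialgebraic and whose second component is non-constant.
\end{teo}

By analytic cell decomposition, we can shorten such a path so that it is real analytic.

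Let $\check X$ be the Grassmannian of Lagrangian planes in $\CC^4$. It has dimension $3$ and contains the Siegel upper half-space $X$.

\begin{teo}[Ax--Schanuel; \cite{MPT}, Theorem 1.1]\label{AS}
Let $W\subseteq\check X^r\times\cA_{2,3}^r$ be an irreducible subvariety. Let $W_0$ be an irreducible analytic component of its intersection with the graph of $X^r\to\cA_{2,3}^r$. If the image of $W_0$ in $\cA_{2,3}^r$ lies in no proper weakly special subvariety, then $\dim W\geq3r+\dim W_0$.
\end{teo}

\begin{prop}[\cite{OAI1}, Section 2.4]\label{correspondences}
Let $C_1$ and $C_2$ be Hodge generic curves in $\cA_2$. There are only finitely many irreducible curves in $C_1\times C_2$ that dominate both factors and along which the two abelian surfaces are generically isogenous.
\end{prop}

We also note that a non-scalar $4\times4$ matrix stabilizes only a proper closed subset of the points of $\check X$. Indeed, every line in $\CC^4$ is the intersection of two Lagrangian planes.

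\subsection{Two families over a curve}

\begin{proof}[Proof of Theorem \ref{twofamilies}]
After passing to a finite cover, we may assume that $A$ and $B$ have level $3$ structures, and that everything is defined over a number field $k\subset\CC$. Then $A$ extends to the smooth completion $\overline U$. By Section \ref{comparing}, $h_F(A_P)$ is an ample height on $\overline U$.

Let $P$ be a point as in the statement, and let $d:=[k(P):k]$. We call a quantity \emph{small} if it is at most $cd^c$, with $c$ independent of $P$. By Theorem \ref{LGO}, the degree $n$ attached to $A_P$ and the height of $P$ are small. By the comparison of the Faltings height with a height on the moduli space (\cite{Fal}, Section 3), so is $h_F(B_P)$.

The endomorphism estimates of \cite{MW} bound the discriminant of $\End(B_P)$, for the Rosati form, polynomially in $d$ and $h_F(B_P)$. By Minkowski's theorem, $B_P$ therefore has an endomorphism of small Rosati norm outside the generic endomorphism algebra.

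Cover $U(\CC)$ by finitely many discs and sectors at the punctures, and choose symplectic bases of homology on each of them. The period maps on these sets are definable. On a sector with algebraic local parameter $t$, the nilpotent orbit theorem shows that the Gram matrix of the Riemann form and its inverse have entries $O(1+|\log|t||)$. At the conjugates of $P$, this is small, by Liouville's inequality. Hence, at every conjugate of $P$, the endomorphism $\epsilon$ and the chosen endomorphism of $B_P$ yield integral matrices with small entries.

One set $\Omega$ of our cover contains $\gg d$ conjugates of $P$. Let $x(t)$ and $x'(t)$ denote the Hodge subspaces of $A_t$ and $B_t$, for $t\in\Omega$. Let $\mathcal Z$ be the definable set of triples $(u,u',t)$, with $t\in\Omega$, such that
\begin{itemize}
\item $u$ is a non-scalar real matrix stabilizing $x(t)$, and
\item $u'$ is a real matrix that stabilizes $x'(t)$ but does not stabilize every point of $x'(\Omega)$.
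\end{itemize}
An integral matrix stabilizing every point of $x'(\Omega)$ is a generic endomorphism. Hence, the conjugates of $P$ in $\Omega$ give points of $\mathcal Z$. If $d$ is sufficiently large, Theorem \ref{counting} yields a path in $\mathcal Z$. The complex Zariski closure $\Theta$ of its $(u,u')$-component has dimension at most $1$.

Let $\check X'$ be the Zariski closure of $x'(\Omega)$, which is irreducible. The Zariski closure of $(x,x')(\Omega)$ is stable under monodromy. By Lemma \ref{monodromy}, it is equal to $\check X\times\check X'$.

Let $\Theta^\circ\subseteq\Theta$ be the open subset on which $u$ is not scalar and $u'$ does not stabilize every point of $\check X'$. For each point of $\Theta^\circ$, the pairs in $\check X\times\check X'$ that it stabilizes form a subset of codimension at least $2$. The union of these subsets is therefore not Zariski dense. However, it contains $(x(t),x'(t))$ for all $t$ on a non-constant path. By analytic continuation, its closure contains $(x,x')(\Omega)$, a contradiction.

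Thus, $d$ is bounded. Then so is the height of $P$, and Northcott's theorem finishes the proof.
\end{proof}

\subsection{Complete subvarieties}

\begin{proof}[Proof of Theorem \ref{maintheorem}]
Suppose that the split points are Zariski dense in $V$. There is no complete surface in $\cA_2$, since the divisor of products of elliptic curves and its complement are both affine. No coordinate is constant on $V$, since it would be split and $V$ is Hodge generic. Hence, every coordinate projection of $V$ is a complete Hodge generic curve.

Let $C_1,\ldots,C_r$ be complete families lying above these curves. We replace $V$ by an irreducible subvariety of $C_1\times\cdots\times C_r$ mapping onto it. Next, we project to a minimal set of factors whose product is not dominated by $V$. After this, $r\geq2$, the variety $V$ is a hypersurface, and each projection of $V$ omitting one factor is generically finite.

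Let $V^\circ$ be obtained from $V$ by removing
\begin{itemize}
\item[(1)] the positive-dimensional fibres of these $r$ projections, and
\item[(2)] the preimages of the curves of Proposition \ref{correspondences}, for each pair of distinct factors.
\end{itemize}
Since $V$ is Hodge generic, $V^\circ$ is a dense open subset. It therefore contains infinitely many split points. By Theorem \ref{LGO} and Northcott's theorem, their degrees $d$ over a fixed field of definition are unbounded.

Cover each $C_i(\CC)$ by finitely many relatively compact coordinate discs, with period maps $x_i$. At each conjugate of a split point of $V^\circ$, the endomorphisms $\epsilon$ of the $r$ surfaces have integral matrices with entries $O(d^\kappa)$, by Theorem \ref{LGO}. We apply Theorem \ref{counting} on a product of discs containing $\gg d$ conjugates. For large $d$, we obtain a real analytic path
\[
(u_1,\ldots,u_r;\,t_1,\ldots,t_r)
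\]
with the following properties. The point $(t_1,\ldots,t_r)$ lies in $V^\circ$ and is non-constant. Each $u_i$ is a non-scalar matrix stabilizing $x_i(t_i)$. The Zariski closure of the path $(u_1,\ldots,u_r)$ has dimension at most $1$.

Let $J$ be the set of indices for which $t_i$ is non-constant. Let $V'\subseteq\prod_{i\in J}C_i$ be the Zariski closure of the path $(t_i)_{i\in J}$, which is irreducible. By (2), no two of the abelian surfaces are generically isogenous over $V'$. By Lemma \ref{monodromy}, the algebraic monodromy group of the smooth locus of $V'$ is $\Sp_4^J$. Hence, the image of $V'$ lies in no proper weakly special subvariety of $\cA_{2,3}^J$.

On the other hand, the path $(x_i(t_i))_{i\in J}$ lies in an irreducible subvariety of $\check X^J$ of dimension at most $2|J|+1$. We apply Theorem \ref{AS} to the product of this subvariety with the image of $V'$, taking for $W_0$ a component containing an arc of our path. We obtain
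\[
2|J|+1+\dim V'\geq3|J|+1.
\]
Therefore, $V'=\prod_{i\in J}C_i$. The remaining coordinates are constant along the path. Hence, each point of the path lies on a positive-dimensional fibre of one of the projections in (1). This contradicts the definition of $V^\circ$.
\end{proof}

\end{document}
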